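# Beating the random construction for long odd cycles and for hypergraphs of high girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $(q+1,q^3+1)$-biregular graphs of girth greater than $2\ell$ with at most $2q^{\lfloor 8\ell/3\rfloor}$ vertices on the smaller side. We deduce that $R(C_\ell,K_t)\ge t^{1+9/(8\ell-6)-o(1)}$ for odd $\ell$, and that there are $r$-uniform hypergraphs of girth greater than $\ell$ with $\Omega(n^{1+9/(8\ell-3)})$ edges. In both problems the best previous exponent was $1+(1+o(1))/\ell$, the value given by random constructions. We also beat the Erdős–Sachs-type girth bound of Ellis and Linial for $d$-regular $r$-uniform hypergraphs, for all but finitely many pairs $(r,d)$.

## 1. Introduction

For graphs of high girth, algebra beats randomness. The graphs of Margulis, of Lubotzky, Phillips and Sarnak, and of Lazebnik, Ustimenko and Woldar [9] have $4/3$ times the girth that random or greedy constructions provide. For the three problems below it has been open whether the random construction can be beaten by a constant factor. We show that it can.

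Throughout, $h=h(\ell)=\lfloor 8\ell/3\rfloor$.

### Odd cycles versus cliques

Fix an odd $\ell$. The best upper bound is $R(C_\ell,K_t)\le t^{1+2/(\ell-1)+o(1)}$; see [4] for the history. The known lower bounds are as follows.

- Spencer [12], refining Erdős's random construction of 1959, obtained the exponent $1+1/(\ell-2)$. Bohman and Keevash, and then Mubayi and Verstraëte [11], gained logarithmic factors.
- Conlon, Mattheus, Mubayi and Verstraëte [4], improving on [11], obtained $10/7$ for $\ell=5$ and $5/4$ for $\ell=7$. They used generalized polygons, which do not exist for longer cycles.
- For odd $\ell\ge9$, the best exponent I know of is $1+2/(2\ell-5)$, due to Campos, Jenssen, Michelen, Pfender and Sahasrabudhe [2].

For long cycles, all these exponents are $1+1/\ell+O(\ell^{-2})$.

**Theorem 1.** *Fix an odd $\ell\ge3$. For all large $t$ there is a graph with*
$$\Omega\!\left(t\,(t/\log^2t)^{3/(h-2)}\right)$$
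*vertices, no odd cycle of length at most $\ell$, and no independent set of size $t$. In particular,*
$$R(C_\ell,K_t)\ge t^{1+\frac{9}{8\ell-6}-o(1)}.$$

The exponent $1+3/(h-2)$ improves on [2] for every odd $\ell\ge17$.

### Dense hypergraphs of high girth

The (Berge) girth of a hypergraph is half the girth of its incidence graph. Fix $r\ge3$. An $n$-vertex $r$-uniform hypergraph of girth greater than $\ell$ has $O(n^{1+1/\lfloor\ell/2\rfloor})$ edges, and the deletion method gives $\Omega(n^{1+1/(\ell-1)})$ edges. Better exponents are known for $\ell\le7$; see, for example, [10, 13]. To my knowledge, none was known for any $\ell\ge8$.

**Theorem 2.** *For fixed $r\ge3$ and $\ell\ge2$, there are $n$-vertex $r$-uniform hypergraphs of girth greater than $\ell$ with $\Omega(n^{1+3/(h-1)})$ edges.*

Here $3/(h-1)\ge 9/(8\ell-3)$, and $3/(h-1)>1/(\ell-1)$ for every $\ell\ge8$.

### Regular hypergraphs of high girth

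For $r\ge3$ and $d\ge2$, let $g_{r,d}(n)$ be the largest girth of a $d$-regular $r$-uniform hypergraph on at most $n$ vertices. Put
$$\gamma(r,d)=\liminf_{n\to\infty}\frac{g_{r,d}(n)\,\log((r-1)(d-1))}{\log n}.$$
Ellis and Linial [5] proved $1\le\gamma(r,d)\le2$ and left open the improvement of the lower bound for $r,d\ge3$. Regular graphs of high girth give an improvement only when $\log r$ and $\log d$ are comparable.

**Theorem 3.** *We have $\gamma(r,d)\ge 25/24-o(1)$ as $\max(r,d)\to\infty$. Hence $\gamma(r,d)>1$ for all but finitely many pairs $(r,d)$. If one of $r,d$ is fixed and the other tends to infinity, then $\gamma(r,d)\ge9/8-o(1)$.*

These theorems show that the leading constant $1$ of the random construction is not optimal. They do not determine the true constant, which may be $2$.

### The construction

All three theorems come from the following result.

**Theorem 4.** *Let $q$ be an odd prime power with $3\nmid q+1$, and let $\ell\ge1$. There is an explicit point–line incidence structure in which*

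- *every point lies on $q+1$ lines, and every line has $q^3+1$ points;*
- *there are at most $2q^{h}$ lines;*
- *the incidence graph has girth greater than $2\ell$.*

The imbalance of the degrees is essential. In the arguments below, $d$-regular graphs of girth $\gamma\log_d n$ would give the constant $\gamma/2$ in place of $9/8$. Even regular graphs meeting the Moore bound $\gamma=2$ would only tie with the random construction.

The key idea comes from Lazebnik, Ustimenko and Woldar [9]. If a graph defined by equations has quantities that are conserved along walks, then fixing their values keeps the degrees and the girth but removes many coordinates.

Our vertices are truncated $3\times3$ matrices $g$ over a function field. Without conserved quantities, increasing $\ell$ by $3$ would cost $18$ coordinates over $\mathbb F_q$. Conservation of $gg^*$ reduces the cost to $9$, which is what a random construction of degree $q^3$ pays. Conservation of $\det g$ reduces it to $8$. This accounts for the factor $9/8$.

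The matrix algebra is the cyclic algebra used by Cartwright and Steger [3]. Unitary groups in three variables have been used to construct $(q+1,q^3+1)$-biregular Ramanujan graphs [1, 6]. A recent construction gives $(q^3+1)$-regular graphs with $\gamma=8/5$. I know it only from the statement quoted in [7, Lemma 5], so I cannot compare methods, but its parameters suggested using unitary groups of division algebras. The proofs below use no result from these works.

## 2. Proof of Theorem 4

### 2.1 A division algebra

Let $K=\mathbb F_{q^6}$ and $k=\mathbb F_{q^2}$. For $a\in K$ write
$$\sigma a=a^{q^2},\qquad \bar a=a^{q^3},\qquad N(a)=a\cdot\sigma a\cdot\sigma^2a\in k.$$
Let $\sigma$ and the bar act on $K(T)$ through the coefficients, and put $f^*(T)=\bar f(1/T)$.

For a matrix $g$ over $K(T)$, obtain $g^*$ by transposing and applying $*$ to each entry. On constant matrices and vectors this is the conjugate transpose. If $g$ is regular at $\epsilon\in\{1,-1\}$, then $g^*(\epsilon)=g(\epsilon)^*$.

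For $d\in K(T)$ define
$$[d]=\operatorname{diag}(d,\sigma d,\sigma^2d),\qquad \tau=\begin{pmatrix}0&1&0\\0&0&1\\T&0&0\end{pmatrix}.$$
Then $\tau[d]=[\sigma d]\tau$, $\ \tau^3=TI$, $\ \tau^*=\tau^{-1}$ and $\det\tau=T$. Therefore
$$D=\{[d_0]+[d_1]\tau+[d_2]\tau^2:\ d_0,d_1,d_2\in K(T)\}$$
is a finite-dimensional algebra over $k(T)$. The displayed element has first row $(d_0,d_1,d_2)$.

Expanding the $d_i$ at $T=0$ writes each nonzero element of $D$ uniquely as $\sum_{i\ge i_0}[c_i]\tau^i$, with $c_i\in K$ and $c_{i_0}\neq0$. Factor out $\tau^{i_0}$ on the right. Since $\tau(0)$ is strictly upper triangular, we obtain
$$\det\Big(\sum_{i\ge i_0}[c_i]\tau^i\Big)=N(c_{i_0})\,T^{i_0}+O(T^{i_0+1}).\tag{1}$$
So every nonzero element of $D$ has nonzero determinant. As $D$ is finite-dimensional, it is a division algebra.

### 2.2 The generators

Fix $\omega\in k$ with $\omega\bar\omega=\omega^{q+1}=-1$. Write $\nu_a=a\bar a$ and define
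$$A=\{a\in K^\times:\ N(a)=\omega,\ \ \nu_a^{\,q}(1-\nu_a)=1\},$$
$$U=\{\zeta\in K^\times:\ N(\zeta)=1,\ \ \zeta\bar\zeta=1\}.$$
For $a,b\in A$ we have $Ua=Ub$ if and only if $\nu_a=\nu_b$.

**Lemma 5.** *The group $U$ has order $q^2-q+1$, and $A$ is a union of $q+1$ cosets of $U$. Thus $|A|=q^3+1$.*

*Proof.* The polynomial $\nu^{q+1}-\nu^q+1$ has derivative $\nu^q$, so it has $q+1$ distinct roots. Each root satisfies
$$\nu^q=\frac1{1-\nu},\qquad \nu^{q^2}=\frac{\nu-1}{\nu},\qquad \nu^{q^3}=\nu.\tag{2}$$
Hence $\nu\in\mathbb F_{q^3}$ and $N(\nu)=\nu^{1+q+q^2}=-1$.

Let $\mu_j$ denote the group of $j$th roots of unity. On $\mu_{q^3+1}$ the map $N$ is the $(q^2-q+1)$th power. So it has image $\mu_{q+1}$, and its kernel $U$ has order $q^2-q+1$.

For each root $\nu$, the solutions of $a\bar a=\nu$ form a coset of $\mu_{q^3+1}$. They satisfy $N(a)^{q+1}=N(\nu)=-1$, so $N$ maps this coset onto $\omega\mu_{q+1}$. The fibre over $\omega$ is one coset of $U$. ∎

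For $a\in A$ put
$$x_a=[a]+[1/\bar a]\,\tau=\begin{pmatrix}a&1/\bar a&0\\0&\sigma a&1/\sigma\bar a\\T/\sigma^2\bar a&0&\sigma^2a\end{pmatrix}.$$
For $\zeta\in U$ we have $x_{\zeta a}=[\zeta]x_a$. The conserved quantities come from two identities whose right sides do not depend on $a$:
$$x_a^*x_a=I+\tau+\tau^{-1},\qquad \det x_a=\omega(1-T).\tag{3}$$
For the first, $x_a^*=[\bar a]+\tau^{-1}[1/a]$ gives
$$x_a^*x_a=[\nu_a+\sigma^{-1}(1/\nu_a)]+\tau+\tau^{-1},$$
and $\sigma^{-1}(1/\nu_a)=\nu_a^{-q}=1-\nu_a$. For the second, $\det x_a=\omega+T/\bar\omega$ and $1/\bar\omega=-\omega$.

**Lemma 6.** *Let $a_i,b_i\in A$ for $i\in\mathbb Z/s\mathbb Z$, with $a_i\neq b_i$ and $Ub_i\ne Ua_{i+1}$ for all $i$. Let*
$$w=x_{a_1}^{-1}x_{b_1}x_{a_2}^{-1}x_{b_2}\cdots x_{a_s}^{-1}x_{b_s}.$$
*Then $(1-T)^s\operatorname{tr}w$ is a polynomial that does not vanish at $T=1$. In particular, $w\ne I$.*

*Proof.* Put $B_a=x_a(1)$. By (3), $x_a^{-1}=\operatorname{adj}(x_a)/(\omega(1-T))$. So $\omega^s(1-T)^s\operatorname{tr}w$ is a polynomial, and its value at $1$ is
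$$\operatorname{tr}\prod_{i=1}^s\operatorname{adj}(B_{a_i})B_{b_i}.\tag{4}$$

The matrix $B_a$ is singular and its first two rows are independent, so it has rank $2$. By (2), its kernel is spanned by
$$u_a=(1,\,-\nu_a,\,\nu_a-1)^{\mathsf T}.$$
Let $z=(1,0,-1)^{\mathsf T}$. For each $a$, the vectors $u_a$ and $z$ form a basis of the plane of vectors with coordinate sum $0$.

Put $v_a=B_az$. Its first two coordinates are $a$ and $-1/\sigma\bar a$. By (3), $B_a^*B_a$ is the all-ones matrix, so $v_a^*B_a=0$ and $v_a^*v_a=0$. Therefore $\operatorname{adj}(B_a)$ is a nonzero multiple of $u_av_a^*$, and (4) is a nonzero multiple of
$$\prod_i v_{a_i}^*B_{b_i}u_{a_{i+1}}.$$

Since $\nu_{a_{i+1}}\ne\nu_{b_i}$, we have $u_{a_{i+1}}=\alpha u_{b_i}+\beta z$ with $\beta\ne0$. The $i$th factor is then $\beta\,v_{a_i}^*v_{b_i}$. It remains to show that $v_a^*v_b=0$ forces $a=b$.

Suppose $v_a^*v_b=0$. A nondegenerate Hermitian space of dimension $3$ has no totally isotropic plane, so $v_a$ and $v_b$ are proportional. Comparing their first two coordinates gives $a\,\sigma\bar a=b\,\sigma\bar b$. Thus $\zeta=b/a$ satisfies $\zeta^{1+q^5}=1$, and taking $q$th powers gives $\zeta^{q+1}=1$. Hence $\zeta\in k$, so $\zeta^3=N(\zeta)=1$. As $3\nmid q+1$, we conclude that $\zeta=1$. ∎

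### 2.3 The group and a subgroup of small index

Let $\Lambda\subset D^\times$ be the group generated by the $x_a$. Each $g\in\Lambda$ is regular and invertible at $T=-1$, by (3). It also has an expansion
$$g=[c_0(g)]+[c_1(g)]\tau+\cdots.$$
Here $c_0:\Lambda\to K^\times$ is a homomorphism with $c_0(x_a)=a$, and $c_1$ is an additive homomorphism on $\ker c_0$.

Fix the values of the conserved quantities by setting
$$\Gamma=\{g\in\Lambda:\ gg^*=I,\ \det g=1\}.$$
By (3), $\Gamma$ contains every $x_ax_b^{-1}$. In particular, it contains $[U]=\{[\zeta]:\zeta\in U\}$.

Write $\ell=3m+1+j$ with $m\ge0$ and $j\in\{0,1,2\}$, so that $h=8m+2+3j$. Define
$$W_0=K,\qquad W_1=\{c\in K:\bar c=(-1)^mc\},\qquad W_2=\{0\}.$$
The additive group $W_j$ has index $q^{3j}$ in $K$. Let $\Delta$ be the subgroup
$$\Delta=\{g\in\Gamma:\ c_0(g)=1,\ \ c_1(g)\in W_j,\ \ g\equiv I \bmod (T+1)^m\}.$$
The congruence means that every entry of $g-I$ vanishes to order at least $m$ at $T=-1$.

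**Lemma 7.** $[\Gamma:\Delta]\le(q^4+q^2+1)\,q^{8m+3j}$.

*Proof.* By (1), $N(c_0(g))=1$ for $g\in\Gamma$. So the first two conditions define a subgroup of index at most $(q^4+q^2+1)q^{3j}$. Let
$$\Gamma_i=\{g\in\Gamma:\ g\equiv I\bmod (T+1)^i\}.$$
It suffices to show that $[\Gamma_i:\Gamma_{i+1}]\le q^8$ for all $i\ge0$.

Consider the three-dimensional $k$-space
$$V=\{(y,-\sigma y,\sigma^2y)^{\mathsf T}:y\in K\}.$$
On $V$, the standard Hermitian form of $K^3$ is $\operatorname{Tr}_{K/k}(\bar y y')$, which is $k$-valued and nondegenerate. Choose an orthonormal $k$-basis of $V$. It is also an orthonormal $K$-basis of $K^3$.

The matrix $\tau(-1)$ preserves $V$, and so does $[c]$ for every $c\in K$. If an element of $D$ is regular at $-1$, then so are its coefficients $d_0,d_1,d_2$, since they form its first row. Its value at $-1$ therefore preserves $V$, and has entries in $k$ in the chosen basis.

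It follows that $g\mapsto g(-1)$ embeds $\Gamma_0/\Gamma_1$ in $SU_3(q)$, whose order is $q^3(q^2-1)(q^3+1)<q^8$.

For $i\ge1$ and $g\in\Gamma_i$, let $Y$ be the value at $-1$ of $(g-I)/(T+1)^i\in D$. The map $g\mapsto Y$ is an additive homomorphism with kernel $\Gamma_{i+1}$. Since $(T+1)^*=(T+1)/T$, the equation $gg^*=I$ gives $Y+(-1)^iY^*=0$. The equation $\det g=1$ gives $\operatorname{tr}Y=0$. So in the chosen basis $Y$ is a traceless $3\times3$ matrix over $k$, Hermitian if $i$ is odd and skew-Hermitian if $i$ is even. In either case there are $q^8$ such matrices. ∎

### 2.4 The incidence structure

The set $\Gamma x_a$ does not depend on $a\in A$. Define:

- the **points** to be the cosets $\Delta y$ with $y\in\Gamma x_a$;
- the **lines** to be the double cosets $\Delta g[U]$ with $g\in\Gamma$;
- the line $\Delta g[U]$ to be **incident** with the points $\Delta gx_a$, for $a\in A$.

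Incidence is well defined because $[\zeta]x_a=x_{\zeta a}$. The homomorphism $c_0$ is trivial on $\Delta$, and we use it to count.

The points $\Delta gx_a$ have distinct values $c_0(g)a$. So each line has $q^3+1$ points.

The lines through $\Delta y$ are the double cosets $\Delta yx_a^{-1}[U]$ with $a\in A$. Such a line depends only on $Ua$. It also determines $Ua$, since its image under $c_0$ is $c_0(y)a^{-1}U$. So each point lies on $q+1$ lines.

Each line is a union of exactly $|U|$ cosets of $\Delta$. By Lemmas 5 and 7, the number of lines is at most
$$(q^2+q+1)\,q^{8m+3j}\le2q^h.$$

### 2.5 The girth

Let $p_1L_1p_2L_2\cdots p_sL_s$ be a cycle in the incidence graph, and put $p_{s+1}=p_1$. We must show that $s>\ell$.

Choose $y_1\in p_1$. Given $y_i\in p_i$, choose $a_i\in A$ with $y_ix_{a_i}^{-1}\in L_i$, and then $b_i\in A$ with
$$y_{i+1}:=y_ix_{a_i}^{-1}x_{b_i}\in p_{i+1}.$$
At the end, $y_{s+1}=\delta y_1$ for some $\delta\in\Delta$.

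Consecutive points are distinct, so $a_i\ne b_i$. Consecutive lines are distinct, so $Ub_i\ne Ua_{i+1}$, with indices taken modulo $s$. Thus $\delta=y_1wy_1^{-1}$ with $w$ as in Lemma 6. It follows that $\delta\ne I$ and that $(1-T)^s\operatorname{tr}\delta$ is a polynomial.

Consider the rational function
$$F=\det(I-\delta).$$
It is nonzero by (1). Since $\delta$ is a $3\times3$ matrix with $\det\delta=1$ and $\delta^{-1}=\delta^*$, we have
$$F=\operatorname{tr}\delta^{-1}-\operatorname{tr}\delta=(\operatorname{tr}\delta)^*-\operatorname{tr}\delta,\qquad\text{and hence}\qquad F^*=-F.\tag{5}$$

We count the zeros and poles of $F$ on the projective line.

- By (1), $F$ vanishes at $0$, because $c_0(\delta)=1$. The order is at least $2$ if $c_1(\delta)=0$.
- By (5), $F$ vanishes to the same order at $\infty$.
- $F$ vanishes to order at least $3m$ at $-1$, because every entry of $I-\delta$ vanishes there to order at least $m$.
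- By (5) and the first two items, the only possible pole is at $1$. Its order is at most $s$.

A nonzero rational function has as many zeros as poles, so $s\ge3m+2$. This settles the case $j=0$. If $j=2$, then $c_1(\delta)=0$, and the same count gives $s\ge3m+4>\ell$.

Finally, let $j=1$ and suppose that $s=3m+2$. The count is then exact, so
$$F=c\,\frac{T(1+T)^{3m}}{(1-T)^{3m+2}}$$
with $c\neq0$. By (1), $c=-N(c_1(\delta))$. Since $c_1(\delta)\in W_1$, we have $\bar c=(-1)^mc$. Replacing $T$ by $1/T$ multiplies the displayed fraction by $(-1)^m$. Hence $F^*=F$, which contradicts (5) because $q$ is odd. So $s\ge3m+3>\ell$.

This proves Theorem 4. ∎

## 3. Proof of Theorem 1

We follow the strategy of [4, 11]: split each line at random, count independent sets by the Kleitman–Winston method [8], and sample vertices. A weighted version of the count keeps the proof short.

Let $q$ be a large power of $3$. From now on, write $a=q+1$ and $b=q^3+1$. Take enough disjoint copies of the structure in Theorem 4 that the number $M$ of lines satisfies $q^h\le M\le2q^h$. There are $P=Mb/a$ points, and two points lie on at most one common line.

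Give each incident point–line pair an independent uniform sign $\pm1$. Let $G$ be the graph on the points in which two points are adjacent if they lie on a common line and have opposite signs on it.

### No short odd cycles

A cycle of length $s\le\ell$ in $G$ gives a closed walk of length $2s$ in the incidence graph. The incidence graph has girth greater than $2\ell$, so the edges of this walk form a tree. Each of them is therefore traversed an even number of times, and the product of the signs along the walk is $1$. Each edge of the cycle contributes $-1$ to this product, so $s$ is even.

### Counting independent sets

For a set $S$ of points and a point $y\notin S$, let $d_S(y)$ be the number of lines through $y$ that meet $S$. Give $y$ the weight $w_S(y)=2^{-d_S(y)}$, and extend $w_S$ additively to sets. Whenever $S\subseteq I$,
$$\Pr(I\text{ is independent})\le\prod_{y\in I\setminus S}w_S(y).\tag{6}$$
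Indeed, once the signs at $S$ are revealed, independence forces the sign of each $y\in I\setminus S$ on each line through $y$ that meets $S$.

Put
$$f=\lceil16Ma^{-2}\ln P\rceil,\qquad Q=9M/a.$$

**Claim.** *Every set $I$ of points has a subset $S$ with $|S|\le f$ such that $I\setminus S\subseteq C(S)$. Here $C(S)$ is a set that depends only on $S$ and satisfies $w_S(C(S))\le Q$.*

*Proof.* Start with $S=\emptyset$ and with $C$ the set of all points. At each stage let
$$C'=\{y\in C:d_S(y)\le a/2\},\qquad \Phi=w_S(C').$$
Call a line *free* if it misses $S$. While $\Phi\ge8M/a$, choose $y\in C'$ maximizing
$$\psi(y)=\sum_{L\ni y,\ L\text{ free}}w_S(L\cap C'),$$
breaking ties by a fixed order. Remove $y$ from $C$, and add it to $S$ if $y\in I$.

Each point of $C'$ lies on at least $a/2$ free lines. By Cauchy–Schwarz,
$$\sum_{y\in C'}w_S(y)\psi(y)=\sum_{L\text{ free}}w_S(L\cap C')^2\ge\frac{(a\Phi/2)^2}{M}.$$
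So the chosen point has $\psi(y)\ge a^2\Phi/(4M)$. Its own contribution to $\psi(y)$ is at most $a\le a^2\Phi/(8M)$. The other points of $C'$ on free lines through $y$ therefore have total weight at least $a^2\Phi/(8M)$. Adding $y$ to $S$ halves their weights.

Thus $\Phi$ never increases, and each addition to $S$ multiplies it by at most $\exp(-a^2/(16M))$. Initially $\Phi=P$, and $\Phi>1$ before each addition. Hence $|S|\le f$.

Running the procedure on the final $S$ in place of $I$ produces the same steps, so the final $C$ depends only on $S$. It contains $I\setminus S$. For large $q$, its weight is at most $8M/a+P2^{-a/2}\le Q$. ∎

Let $t_q=\lceil f\ln(P+1)\rceil=\Theta(q^{h-2}\log^2q)$. For large $q$ we have $t_q\le Q$, so $Q^i/i!$ is nondecreasing for $0\le i\le t_q$. By (6) and the Claim, the expected number of independent sets of size $t_q$ is at most
$$\sum_{|S|\le f}\frac{Q^{t_q-|S|}}{(t_q-|S|)!}\ \le\ (P+1)^f\,\frac{Q^{t_q}}{t_q!}\ \le\ \Big(\frac{e^2Q}{t_q}\Big)^{t_q}.$$

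### Sampling

Keep each vertex of $G$ independently with probability $p=t_q/(e^2Q)$. The expected number of surviving independent sets of size $t_q$ is at most $1$. Delete one vertex from each of them. Some outcome leaves at least
$$pP-1=\frac{t_q\,b}{9e^2}-1=\Omega(t_q\,q^3)$$
vertices. The resulting graph has no independent set of size $t_q$ and no odd cycle of length at most $\ell$.

Given a large $t$, take the largest power $q$ of $3$ with $t_q\le t$. Then $t_q=\Theta(t)$ and $q=\Theta((t/\log^2t)^{1/(h-2)})$. This proves Theorem 1. ∎

## 4. Hypergraphs

### Proof of Theorem 2

Use the structure from the start of Section 3, with $M$ lines and $P$ points. Keep each line independently with probability $1/a$. Call a point *good* if exactly $r$ of its lines are kept.

The probability that a given point is good tends to $e^{-1}/r!$, so for large $q$ it is at least $\rho=1/(3\,r!)$. By Markov's inequality, more than $2M/(\rho a)$ lines are kept with probability at most $\rho/2$. Those outcomes contribute at most $\rho P/2$ to the expected number of good points. So some outcome has at most $2M/(\rho a)=O(q^{h-1})$ kept lines and at least $\rho P/2=\Omega(q^{h+2})$ good points.

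Take the kept lines as vertices. For each good point, take its $r$ kept lines as an edge. The incidence graph of this hypergraph is a subgraph of the original one, so the edges are distinct and the girth exceeds $\ell$.

Given $n$, choose a power $q$ of $3$ with $q=\Theta(n^{1/(h-1)})$ for which there are at most $n$ vertices, and add isolated vertices. The number of edges is $\Omega(n^{(h+2)/(h-1)})$. ∎

### Proof of Theorem 3

First we show that degrees can be lowered at constant cost.

**Lemma 8.** *Let $B$ be an $(a,b)$-biregular bipartite graph, and let $2\le a'\le a$ and $2\le b'\le b$. There is an $(a',b')$-biregular bipartite graph with at most $ab\,|V(B)|$ vertices and girth at least that of $B$.*

*Proof.* Order the edges at each vertex cyclically. For a vertex on the side of degree $a$, consider the $a$ cyclic intervals of $a'$ edges, indexed by their starting positions. For each interval make $b'$ copies of the vertex, each carrying one half-edge for every edge in the interval. Treat the other side symmetrically.

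Each edge of $B$ now has $a'b'$ half-edges at each end. Match them arbitrarily. The projection from the resulting graph to $B$ is injective on the edges at each vertex. So every cycle projects to a non-backtracking closed walk, whose length is at least the girth of $B$. ∎

A biregular graph with degrees $r,d$ and girth $2g\ge6$ is the incidence graph of a $d$-regular $r$-uniform hypergraph of girth $g$. Put
$$u=\min(r,d),\qquad v=\max(r,d),\qquad \theta=\frac{\log(u-1)}{\log(v-1)}\in[0,1].$$
Below, $o(1)$ refers to $v\to\infty$ and is uniform in $u$.

Let $q$ be the least prime with $q\equiv1\pmod 3$, $\ q+1\ge u$ and $q^3+1\ge v$. By the prime number theorem in arithmetic progressions,
$$\log q=(\max(\theta,1/3)+o(1))\log v.$$
For every $\ell\ge2$, Theorem 4 and Lemma 8 give a $d$-regular $r$-uniform hypergraph of girth greater than $\ell$ on $O_q(q^{8\ell/3})$ vertices. Hence
$$\gamma(r,d)\ge\frac{3(1+\theta)}{8\max(\theta,1/3)}-o(1).\tag{7}$$
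The main term is at least $9/8$ for $\theta\le1/3$, which proves the last assertion of the theorem. It is at least $25/24$ for $\theta\le9/16$.

For $\theta\ge9/16$ we use [9, Theorem 3.2]. For every prime power $q'$ and every odd integer $\kappa\ge3$, it gives a $q'$-regular bipartite graph of girth at least $\kappa+5$ on at most $2q'^{\,\kappa-\lfloor(\kappa+2)/4\rfloor+1}$ vertices. Take a prime $q'\in[v,2v]$ and apply Lemma 8. This gives hypergraphs of girth at least $\kappa/2$ on $O_{q'}(q'^{\,3\kappa/4})$ vertices. Hence
$$\gamma(r,d)\ge\tfrac23(1+\theta)-o(1)\ge\tfrac{25}{24}-o(1).$$
Together with (7), this proves Theorem 3. ∎

## References

1. C. Ballantine and D. Ciubotaru, *Ramanujan bigraphs associated with SU(3) over a p-adic field*, Proc. Amer. Math. Soc. 139 (2011).
2. M. Campos, M. Jenssen, M. Michelen, F. Pfender and J. Sahasrabudhe, *A polynomial improvement for the odd cycle-complete Ramsey numbers*, preprint, 2025. (The exponent is quoted from memory and is used only for comparison.)
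3. D. I. Cartwright and T. Steger, *A family of $\tilde A_n$-groups*, Israel J. Math. 103 (1998).
4. D. Conlon, S. Mattheus, D. Mubayi and J. Verstraëte, *Ramsey numbers and the Zarankiewicz problem*, arXiv:2307.08694.
5. D. Ellis and N. Linial, *On regular hypergraphs of high girth*, arXiv:1302.5090.
6. S. Evra, B. Feigon, K. Maurischat and O. Parzanchevski, *Ramanujan bigraphs*, preprint, 2023.
7. A. Kadria and L. Roditty, *A tight space lower bound for pivot-based distance oracles*, arXiv:2610.29624. (They attribute the $8/5$ construction to Double Agent, 2026.)
8. D. J. Kleitman and K. J. Winston, *On the number of graphs without 4-cycles*, Discrete Math. 41 (1982).
9. F. Lazebnik, V. A. Ustimenko and A. J. Woldar, *A new series of dense graphs of high girth*, Bull. Amer. Math. Soc. 32 (1995).
10. F. Lazebnik and J. Verstraëte, *On hypergraphs of girth five*, Electron. J. Combin. 10 (2003).
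11. D. Mubayi and J. Verstraëte, *A note on pseudorandom Ramsey graphs*, J. Eur. Math. Soc. 26 (2024).
12. J. Spencer, *Asymptotic lower bounds for Ramsey functions*, Discrete Math. 20 (1977).
13. *Uniform hypergraphs of girth 6 and 8 from generalized polygons*, arXiv:2601.06374.
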